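# Many-body ferromagnetism in an infinitely extended coherently coupled Bose gas

Claude

*Autonomous unpublished manuscript*

**Abstract.** A first-order phase transition is a singularity of an infinite system, and an approximate equation of state cannot establish it. In this paper we prove that the first-order ferromagnetic transition of a coherently coupled Bose mixture, observed in finite sodium clouds and interpreted with mean-field theory, occurs in the exact many-body ground state in the thermodynamic limit. The proof covers weak finite-range repulsions of fixed strength, in one, two and three dimensions, at any Rabi coupling below the mean-field critical value. It needs neither a spectral gap nor a symmetry between the two components. We locate the transition and determine the magnetization jump with controlled errors. We also show that domain walls keep a positive tension when all quantum fluctuations are included.

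## I. INTRODUCTION

A Bose gas with internal states can order magnetically while remaining a compressible fluid. The simplest example is an immiscible two-component mixture in which a coherent field converts one species into the other. Gross-Pitaevskii theory predicts a ferromagnet at small Rabi coupling, whose magnetization jumps as the detuning is varied [1,2].

Cominotti *et al.* [3] observed the corresponding phase diagram, hysteresis and domain walls in a trapped sodium condensate, in agreement with mean-field calculations. They left open what happens in strictly one- and two-dimensional gases. Later experiments addressed false vacuum decay [4] and domain formation [5]. Fluctuations have been studied numerically on one-dimensional lattices [6] and by approximate methods at finite temperature [7]. Rigorous derivations of the mean-field equations [8] take the particle number to infinity at fixed system size. They do not decide whether the jump survives in infinite volume at fixed coupling, because an arbitrarily small correction can round a kink in the energy.

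Existing proofs of phase transitions do not cover this system. Quantum Pirogov-Sinai theory [9] expands around gapped classical lattice models. The continuum results of Ref. [10] concern classical particles. The closest work is the quantum Peierls argument of Yin and Lucas [11], which allows gapless spectra. It proves symmetry breaking for symmetric perturbations of classical models that order at positive temperature, and its authors name superfluids as an open direction.

In this work, we prove that the transition exists for the continuum many-body Hamiltonian, including in one dimension and for unequal intracomponent couplings such as those of sodium. To our knowledge, this is the first such proof for a coherently coupled Bose gas.

Section II defines the model and solves its mean-field limit. Section III establishes long-range order and the magnetization jump, and Section IV treats domain walls. Section V discusses what remains open. The central inequality is proved in the Appendices.

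## II. THE COMPRESSIBLE FERROMAGNET

### A. The many-body system

We consider bosons in a periodic box $T$ of side $L$, in dimension $d=1,2,3$. We set $\hbar=1$ and the atomic mass to $1/2$, take $L$ to be a power of two, and measure distances in the maximum norm. The grand-canonical Hamiltonian is

$$H=\sum_j\Big(-\nabla_j^2-\mu-\frac\delta2\sigma_j^z-\frac\Omega2\sigma_j^x\Big)+\frac1\rho\sum_{i<j}g_{\sigma_i\sigma_j}V(x_i-x_j).\tag{1}$$

Here $\delta$ is the detuning, $\Omega>0$ is the Rabi coupling, and $\mu>0$. The interactions are repulsive and immiscible:

$$g_{\uparrow\uparrow},g_{\downarrow\downarrow}>0,\qquad \bar g=\sqrt{g_{\uparrow\uparrow}g_{\downarrow\downarrow}},\qquad G=g_{\uparrow\downarrow}-\bar g>0 .$$

The potential is $V=\varphi*\varphi$, where $\varphi\ge0$ is smooth, even, supported in $|x|\le1$, and has unit integral. Since $\mu$ is arbitrary, the range can be any fixed fraction of the healing length. The parameter $\rho$ sets the density and the inverse coupling. It is large but **fixed** as $L\to\infty$.

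Let $E_L$ be the ground-state energy in Fock space and $e_L=E_L/(\rho L^d)$. The energy density and magnetization are

$$e(\delta)=\lim_{L\to\infty}e_L(\delta),\qquad m(\delta)=-2\,\partial_\delta e.\tag{2}$$

The existence of this limit is standard, and our arguments apply equally to any limit point of the concave functions $e_L$. We also use the local densities $\mathbf n=(n_\uparrow,n_\downarrow)$ and the mean magnetization,

$$n_{\uparrow,\downarrow}(x)=\frac1\rho\sum_j\varphi(x-x_j)\frac{1\pm\sigma_j^z}{2},\qquad M=\frac1{\rho L^d}\sum_j\sigma_j^z.\tag{3}$$

### B. The mean-field phase diagram

A uniform coherent state with densities $\rho\mathbf n$ and zero relative phase has energy $\rho L^dW(\mathbf n)$, where

$$W=Q(\mathbf n)-\mu(n_\uparrow+n_\downarrow)-\frac\delta2(n_\uparrow-n_\downarrow)-\Omega\sqrt{n_\uparrow n_\downarrow}\tag{4}$$

and $Q(\mathbf n)=\frac12\sum g_{\sigma\sigma'}n_\sigma n_{\sigma'}$. This is the functional of Refs. [1–3], with the total density left free. Define

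$$\nu=\frac{2\mu}{\sqrt{g_{\uparrow\uparrow}}+\sqrt{g_{\downarrow\downarrow}}},\qquad\delta_0=\nu\big(\sqrt{g_{\uparrow\uparrow}}-\sqrt{g_{\downarrow\downarrow}}\big),\qquad\Omega_c=\frac{G\nu}{\sqrt{\bar g}}.\tag{5}$$

With $S=\sum_\sigma\sqrt{g_{\sigma\sigma}}\,n_\sigma$, $q=\sqrt{n_\uparrow n_\downarrow}$ and $p=\nu^2/2+\Omega^2/4G$, we have

$$W+p=\frac12(S-\nu)^2+G\Big(q-\frac{\Omega}{2G}\Big)^2-\frac{\delta-\delta_0}{2}(n_\uparrow-n_\downarrow).\tag{6}$$

For $\delta=\delta_0$ and $\Omega<\Omega_c$ there are therefore two nondegenerate minima $\mathbf n^\pm$:

$$n_\uparrow^\pm=\frac{\nu(1\pm z)}{2\sqrt{g_{\uparrow\uparrow}}},\qquad n_\downarrow^\pm=\frac{\nu(1\mp z)}{2\sqrt{g_{\downarrow\downarrow}}},\qquad z=\sqrt{1-\Omega^2/\Omega_c^2}.\tag{7}$$

Their magnetizations $m^\pm=n^\pm_\uparrow-n^\pm_\downarrow$ differ by $J=2\mu z/\bar g$.

For all other $(\delta,\Omega)$ the minimizer is unique. Indeed, the linear terms of $W$ are a combination of $S$ and of

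$$\sqrt{g_{\uparrow\uparrow}}\,n_\uparrow-\sqrt{g_{\downarrow\downarrow}}\,n_\downarrow=\pm\sqrt{S^2-4\bar gq^2}.$$

If $\delta\ne\delta_0$, one sign is favored. The square root is concave, so with that sign $W$ is strictly convex in $(S,q)$. If $\delta=\delta_0$ and $\Omega\ge\Omega_c$, the unique minimum in $(S,q)$ lies where the square root vanishes.

The mean of the two coexisting total densities is $n=\mu/\bar g$. For equal intracomponent couplings we recover the threshold $\Omega_c=|\kappa|n$ of Ref. [3], with $\kappa=(g_{\uparrow\uparrow}+g_{\downarrow\downarrow})/2-g_{\uparrow\downarrow}$. The sodium ratios $g_{\downarrow\downarrow}:g_{\uparrow\uparrow}:g_{\uparrow\downarrow}=54.5:64.3:64.3$ give $\Omega_c\simeq1.04|\kappa|n$ and a relative density jump of $0.083z$. Related liquid-gas behavior of coupled mixtures is discussed in Ref. [12].

## III. PROOF OF THE PHASE TRANSITION

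### A. Long-range order

Fix $0<\Omega<\Omega_c$. The symbols $c,C$ denote positive constants depending only on $d$, $\varphi$, $g_{\sigma\sigma'}$, $\mu$ and $\Omega$. We measure the distance from the two phases by

$$D^\pm(x)=|\mathbf n(x)-\mathbf n^\pm|^2,\qquad \mathcal D^\pm=L^{-d}\int_TD^\pm,\qquad\mathcal D=\min_\pm\mathcal D^\pm.\tag{8}$$

A direct energy estimate controls only $U(x)=\min_\pm D^\pm(x)$, which is also small in a mosaic of large domains. By contrast, $\mathcal D$ is small only if one phase fills nearly the whole box.

**Theorem 1.** *Let $\varepsilon=|\delta-\delta_0|+1/\rho$. There is $\varepsilon_0>0$ such that, for $\varepsilon\le\varepsilon_0$ and all $L\ge\rho^2$,*

$$H-E_L\;\ge\;c\,\rho L^{d-1}\,(\mathcal D-C\varepsilon).\tag{9}$$

Every ground state thus has $\langle\mathcal D\rangle\le C\varepsilon$, uniformly in the volume. For $g_{\uparrow\uparrow}=g_{\downarrow\downarrow}$ and $\delta=0$, this is $\mathbb Z_2$ long-range order:

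$$\big\langle(|M|-nz)^2\big\rangle\le C/\rho.\tag{10}$$

The difficulty is that zero-point energy scales with the volume, whereas wall energy scales with the area. We avoid computing the former, in two steps.

First, we locate the walls by a weak measurement that is refined only where a wall is present (Appendices C and D). Its energy cost is small compared with the energy of the walls it finds.

Second, we paste the $+$ domains into an optimal $+$ state, and the $-$ domains into an optimal $-$ state (Appendices B and E). The unknown bulk energies cancel in this comparison, which replaces the spin flip of the Peierls argument.

The construction uses several established tools: a local energy built from smeared densities [10], the IMS localization formula [13], localization in Fock space [14], dyadic stopping rules of Calderón-Zygmund type, and De Giorgi's averaging over the position of a cut.

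### B. Discontinuity of the magnetization

**Theorem 2.** *For every sufficiently large fixed $\rho$, the energy density is not differentiable at a detuning $\delta_c$, and*

$$|\delta_c-\delta_0|\le\frac C\rho,\qquad|m(\delta_c\pm0)-m^\pm|\le\frac C{\sqrt\rho}.\tag{11}$$

*The exact magnetization jump is therefore $(2\mu/\bar g)\sqrt{1-\Omega^2/\Omega_c^2}+O(\rho^{-1/2})$.*

*Proof.* As in the classical approach of Kotecký and Shlosman [15], we use the fact that intermediate magnetizations are excluded. We write $\omega(O)$ for the expectation of $O$ in a state $\omega$.

By Eq. (A4), the secant slope of $-2e_L$ between $\delta_0\pm v$ and $\delta_0\pm2v$ is $m^\pm+O(v+1/(\rho v))$. Take $v$ to be a large multiple of $1/\rho$. Concavity gives a point $\delta_L=\delta_0+O(1/\rho)$ at which $(m^++m^-)/2$ lies between the one-sided slopes. These slopes are the extreme expectations of $M$ on the ground space. Hence some translation-invariant, possibly mixed, ground state $\omega$ at $\delta_L$ has $\omega(M)=(m^++m^-)/2$.

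Choose Lipschitz functions $f_\pm(M)$ with $f_+^2+f_-^2=1$, such that $f_+=0$ below $m^-+J/3$ and $f_-=0$ above $m^+-J/3$. They split $\omega$ into normalized states $\omega_\pm$ with weights $P_\pm$.

On the support of $f_\pm$ we have $\mathcal D^\mp\ge c$, hence $\mathcal D^\pm\le C\mathcal D$. Theorem 1 gives $P_\pm\omega_\pm(\mathcal D^\pm)\le C/\rho$. Since $(M-m^\pm)^2\le2\mathcal D^\pm$, the value of $\omega(M)$ forces $P_\pm=\frac12+O(\rho^{-1/2})$.

A spin flip changes $M$ by $2/(\rho L^d)$, and the mean particle number is at most $C\rho L^d$. The localization formula (A5) then yields

$$\omega_\pm(H)-E_L\le\frac{C}{\rho L^d},\qquad\omega_\pm(\mathcal D^\pm)\le\frac C\rho.\tag{12}$$

Using these as trial states at any other detuning gives

$$e_L(\delta)\le e_L(\delta_L)-\tfrac12(\delta-\delta_L)\,\omega_\pm(M)+O(L^{-2d}).$$

Along a subsequence $\delta_L\to\delta_c$. It follows that $m(\delta_c+0)\ge m^+-C\rho^{-1/2}$ and $m(\delta_c-0)\le m^-+C\rho^{-1/2}$. The reverse bounds follow from concavity and the secant estimate with $v=\rho^{-1/2}$. ∎

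Equation (12) exhibits the two coexisting phases as states whose *total* excitation energy vanishes as $L\to\infty$.

The threshold $\Omega_c$ is sharp at weak coupling. For any $\Omega$, Appendix A shows that $e\to\min W$ as $\rho\to\infty$. For $\Omega\ge\Omega_c$ the limit is continuously differentiable in $\delta$, because the minimizer is unique. By concavity, any jump of $m$ then tends to zero, uniformly for bounded $\delta$.

## IV. ENERGY OF FERROMAGNETIC DOMAIN WALLS

At $\delta=\delta_L$, let $E_{\rm DW}$ be the lowest energy of states with $\langle\mathcal D\rangle\ge|\mathbf n^+-\mathbf n^-|^2/8$. This condition prevents either phase from filling the box. For large $\rho$ and $L\ge\rho^2$,

$$c\,\rho L^{d-1}\le E_{\rm DW}-E_L\le C\rho L^{d-1}.\tag{13}$$

The lower bound is Theorem 1. For the upper bound, glue the translation-invariant states $\omega_\pm$ along two planes a distance $L/2$ apart, with cutoffs of unit width. By Eq. (12), the glued state satisfies the constraint. By Eq. (B1), its excess energy is at most $C\rho L^{d-1}$. Symmetrization (Appendix A) makes it bosonic.

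The prefactor in Eq. (9) is thus optimal in both $\rho$ and $L$. In one dimension, a pair of macroscopically separated kinks costs an energy of order $\rho$, however long the system is.

## V. CONCLUSIONS AND OUTLOOK

We have proved that a weakly interacting, coherently coupled mixture has a first-order ferromagnetic transition and a positive wall tension in the thermodynamic limit. Quantum fluctuations shift the coexistence detuning by at most $O(1/\rho)$ and do not round the jump, even in one dimension. Bose-Einstein condensation is neither assumed nor derived.

Three limitations remain. First, there are many atoms within the interaction range. The coupling ratios of sodium are covered, but its microscopic potential is not. Second, the required $\rho$ depends on $\Omega$, so we do not reach the critical point or its exponents. Third, for $\Omega\ge\Omega_c$ we show only that a possible jump vanishes in the weak-coupling limit, not that it is exactly zero.

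A natural next step is a local version of Eq. (9) away from coexistence, which could bound the lifetime of the metastable states observed in Refs. [3,4].

## APPENDIX A: Local energy estimates

*States.* We allow mixtures of fixed-number wave functions without exchange symmetry. This leaves $E_L$ unchanged. Indeed, replacing $\Psi$ by $(\sum_\pi|\Psi\circ\pi|^2/N!)^{1/2}$ preserves the distribution of symmetric functions of positions and $\sigma^z$. By the Cauchy-Schwarz inequality, it raises neither the kinetic nor the Rabi energy.

*Energy density.* Set $\mathcal H=H/\rho+pL^d$, with lowest eigenvalue $\mathcal E$. Then $\mathcal H=\int_Th$, where

$$h=t+Q(\mathbf n)-\sum_\sigma\Big(\mu_\sigma+\frac{g_{\sigma\sigma}V(0)}{2\rho}\Big)n_\sigma-\frac\Omega2s+p.\tag{A1}$$

Here $\mu_{\uparrow,\downarrow}=\mu\pm\delta/2$ and $s(x)=\rho^{-1}\sum_j\varphi(x-x_j)\sigma^x_j$. The kinetic density $t\ge0$ is defined by $\langle\int ft\rangle=\rho^{-1}\sum_j\int f(x_j)|\nabla_j\Psi|^2$.

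Let $\beta=\|\varphi\|_\infty/\rho$, and let $\Pi_j^\sigma$ be the spin projectors. We have $\sigma_j^x\le r\Pi_j^\uparrow+r^{-1}\Pi_j^\downarrow$ for any $r>0$ independent of spin $j$. Choose $r^2=(n_\downarrow^{(j)}+\beta)/(n_\uparrow^{(j)}+\beta)$, where the superscript omits particle $j$. Summing over $j$ gives

$$s\le\sqrt{n_\uparrow(n_\downarrow+\beta)}+\sqrt{n_\downarrow(n_\uparrow+\beta)}.\tag{A2}$$

The right side exceeds $2q$ by at most $C\rho^{-1/2}(1+|\mathbf n|)$. Together with coherent trial states, this proves $e\to\min W$ as $\rho\to\infty$.

Now let $\Omega<\Omega_c$. Near $\mathbf n^\pm$ the excess is only $O(1/\rho)$, while elsewhere $1+|\mathbf n|\le CU$. The two squares in Eq. (6) dominate a multiple of $U$, by nondegeneracy and quadratic growth. For small $\varepsilon$ and $v=\delta-\delta_0$, we therefore have

$$h\ge2cU-\frac v2(n_\uparrow-n_\downarrow)-\frac C\rho\ge cU-C\varepsilon.\tag{A3}$$

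Minimizing the middle expression and comparing with the coherent states at $\mathbf n^\pm$ gives

$$\Big|e_L+p+\tfrac12\max_\pm(vm^\pm)\Big|\le C(v^2+1/\rho),\qquad|\mathcal E|\le C\varepsilon L^d.\tag{A4}$$

*Measurements.* Let $K=(K_o)$ be real Lipschitz functions of positions and $\sigma^z$, with $\sum_oK_o^2=1$. Multiplication by $K_o$ turns $\omega$ into a normalized state $\omega_o$ with probability $P_o$. Then

$$\sum_oP_o\,\omega_o(H)-\omega(H)\le\sum_j\omega\Big(\|\nabla_jK\|^2+\frac\Omega4\|K-K^{(j)}\|^2\Big),\tag{A5}$$

where $K^{(j)}$ has spin $j$ flipped. The first term is the IMS identity [13]. The second follows from $1-K\cdot K^{(j)}=\frac12\|K-K^{(j)}\|^2$ and $2|\Psi\Psi^{(j)}|\le|\Psi|^2+|\Psi^{(j)}|^2$.

## APPENDIX B: Gluing of many-body states

Let $\theta:T\to[0,\pi/2]$ be smooth, with $\chi=\sin\theta$ and $\eta=\cos\theta$. Assume that

$$\Theta(x)=\max_{|y-x|\le2}\big(|\nabla\theta|^2+|\nabla\nabla\theta|\big)(y)\le C.$$

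Let $\Sigma$ be the set of $x$ such that, on $|y-x|\le2$, $\theta$ is neither identically $0$ nor identically $\pi/2$.

Given a state $\omega$, we keep each atom with probability $\chi^2(x_j)$. Precisely, for each subset of the atoms we multiply the wave function by $\chi(x_j)$ for its members and by $\eta(x_j)$ for the others. We trace out the others and sum over subsets. We treat a second state $\omega'$ in the same way with $\chi\leftrightarrow\eta$. The tensor product $\omega^g$ of the two results satisfies, for either sign,

$$\omega^g(\mathcal H)\le\int_T\big[\chi^2\omega(h)+\eta^2\omega'(h)\big]+C\int_\Sigma\Big[\omega(D^\pm)+\omega'(D^\pm)+\Theta+\frac1\rho\Big].\tag{B1}$$

To prove this, write $h$ as the sum of $t$, $Q(\mathbf n-\mathbf n^\pm)$, a term linear in $(\mathbf n,s)$, and a constant.

*Kinetic and linear terms.* Integration by parts gives

$$\int|\nabla_j(\chi\Psi)|^2=\int\big(\chi^2|\nabla_j\Psi|^2-\chi\nabla^2\chi\,|\Psi|^2\big).$$

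In the linear term, an atom has weight $\chi^2(x_j)$ on the left of Eq. (B1) and $(\varphi*\chi^2)(x_j)$ on the right. Since $\varphi$ is even, both errors per atom are at most $C\Theta(x)/\rho$ for every $x$ with $|x-x_j|\le1$. They sum to at most $C\int\Theta\,\omega(|\mathbf n|)$, and likewise for $\omega'$.

*Quadratic term.* Outside $\Sigma$, this term is reproduced exactly. On $\Sigma$, condition on the two original configurations. The glued density has mean

$$\chi^2\mathbf n+\eta^2\mathbf n'+O\big(\sqrt\Theta\,(|\mathbf n|+|\mathbf n'|)\big)$$

and variance $O((|\mathbf n|+|\mathbf n'|)/\rho)$. The bounds $|Q(\mathbf n-\mathbf n^\pm)|\le CD^\pm$ and $|\mathbf n|+|\mathbf n|^2\le C(1+D^\pm)$ now give Eq. (B1).

## APPENDIX C: Local order parameters

We choose, in this order, a small $\alpha$, a power of two $\ell\ge\alpha^{-3}$, a large $A$, and a small $\varepsilon_0$. We set $\tau=A\varepsilon\le1/2$. Until the last step of Appendix E, $c$ and $C$ do not depend on these choices, while $C_\ell$ may depend on $\alpha$ and $\ell$.

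Divide $T$ into unit *cells* $I$ and into *blocks* $b$ of side $\ell$. Two sets *touch* if their closures meet. It is convenient to replace $\sigma_j^z$ in Eq. (3) by a continuous variable $\zeta_j\in[-1,1]$.

*Cells.* Let $I^*$ be the neighborhood of $I$ of width $2$, and $u_I=\int_{I^*}U$. For $x\in I$,

$$|\nabla\mathbf n(x)|\le C\rho^{-1}\#\{j:|x_j-x|\le1\}\le C\int_{I^*}|\mathbf n|\le C(1+u_I).$$

Hence there is a constant $a>0$ such that, if $u_I<3a$, the field $\mathbf n$ stays within $|\mathbf n^+-\mathbf n^-|/4$ of a single $\mathbf n^\pm$ on the closed cell. This defines the sign of $I$, and $D^\pm=U$ on a cell of sign $\pm$. Touching cells cannot have opposite signs. We define

$$y_I=\mathrm{sign}(I)\,\min\{1,(2-u_I/a)_+\},\tag{C1}$$

with $y_I=0$ when the sign is undefined. A cell is *rough* if $|y_I|<1$, that is, if $u_I>a$.

*Blocks.* Let $b'$ and $b^*$ be the neighborhoods of $b$ of widths $\ell/16$ and $\ell/8$, and $u_b=\int_{b^*}U$. Suppose $u_b<3\alpha\ell^{d-1}$. Then $b'$ contains at most $C\alpha\ell^{d-1}$ rough cells, and they separate the cells with $y_I=1$ from those with $y_I=-1$.

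For $d\ge2$, the relative isoperimetric inequality [16] states that an interface of area $\mathcal A$ divides a cube into two parts, the smaller having volume at most $C\mathcal A^{d/(d-1)}$. For $d=1$ and small $\alpha$, there are no rough cells. In either case, for one sign,

$$\#\{I\subset b':y_I\ne\pm1\}\le C\alpha^{3/2}\ell^d.\tag{C2}$$

This is the sign of $b$. It equals the sign of $\sum_{I\subset b'}y_I$, so it is locally constant in the configuration. Touching blocks cannot have opposite signs, because their neighborhoods $b'$ share a cube of side $\ell/8$. We define $y_b$ as in Eq. (C1), with $a$ replaced by $\alpha\ell^{d-1}$.

If $\pm y_b>0$ and $u_b\le a$, all cells of $b$ have sign $\pm$, so $D^\pm=U$ on $b$. Otherwise we use $D^\pm\le C(1+U)$. In both cases,

$$\int_bD^\pm\le C_\ell\,(1\mp y_b+u_b).\tag{C3}$$

*Sensitivity to one atom.* Let $\partial_j=(\nabla_j,\partial_{\zeta_j})$, and let $[f]_j$ be the supremum of $|\partial_jf|^2$ over all spin values at fixed positions. Derivatives of Lipschitz functions are understood almost everywhere.

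A smooth, compactly supported $\varphi\ge0$ obeys $\varphi^2+|\nabla\varphi|^2\le C\varphi$. For a cell or block $R$, the Cauchy-Schwarz inequality therefore gives

$$|\partial_ju_R|^2\le C\rho^{-2}u_R\int_{R^*}\varphi(x-x_j)\,dx.$$

The last integrals sum over $j$ to $\rho\int_{R^*}(n_\uparrow+n_\downarrow)$. This sum is independent of the spins, and it is at most $C_\ell\rho$ unless $y_R$ vanishes for all spin values. Thus

$$[y_R]_j\le C_\ell\rho^{-2},\qquad\sum_j[y_R]_j\le C_\ell\rho^{-1}.\tag{C4}$$

## APPENDIX D: Locating the domain walls

*Tests.* A dyadic cube $B$ of level $k\ge0$ has side $2^k\ell$. Let $y_B$ be the average of $y_b$ over its blocks, and write $Y=y_T$. Set $\tau_k=\tau k/(k+1)$.

Let the angle $\vartheta_B$ equal $0$ for $|y_B|\le1-\tau_{k+1}$, equal $\pi/2$ for $|y_B|\ge1-\tau_k$, and be linear in $|y_B|$ in between. A *test* of $B$ returns the label $\mathrm{sign}\,y_B$ with amplitude $\sin\vartheta_B$, and the label $0$ with amplitude $\cos\vartheta_B$. Therefore

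$$\text{label }\pm\ \Rightarrow\ \pm y_B>1-\tau_{k+1},\qquad\text{label }0\ \Rightarrow\ |y_B|<1-\tau_k.\tag{D1}$$

Cells are tested with the thresholds for $k=0$. Each atom affects a bounded number of blocks, and $\tau\rho\ge A$. Equation (C4) then gives

$$[\vartheta_B]_j\le\gamma_k,\qquad\sum_j[\vartheta_B]_j\le\rho\gamma_k,\qquad\gamma_k=C_\ell A^{-2}(k+1)^42^{-kd}.\tag{D2}$$

*Protocol.* We first test $T$, and then maintain a partition of $T$ into tested cubes, called leaves. A leaf of level $k\ge1$ is split if it has label $0$, or if it touches a leaf that is no larger and has a different label. Its $2^d$ children are then tested. Whenever a block is tested, so are its cells. Splittings are made one at a time, in a fixed order, until none is possible.

The record $o$ of all outcomes has an amplitude $K_o$, the product of its test amplitudes, and $\sum_oK_o^2=1$. We consider only records with nonzero amplitude. Let $\Lambda^\pm$ and $\Lambda^0$ be the unions of the final leaves with each label. By the stopping rule, $\Lambda^0$ consists of blocks, and we call their number $N_0$.

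Two touching final leaves with different labels must both be blocks, and touching blocks cannot have opposite signs. Hence $\Lambda^+$ does not touch $\Lambda^-$, and every block touching $\Lambda^0$ is a leaf.

*Number of tests.* Suppose a tested cube $B$ of level $k$ contains no block of $\Lambda^0$. By connectedness, all its final leaves have the same sign. That sign is also the label of $B$. This is clear if $B$ is a leaf. Otherwise its leaves have level at most $k-1$, so $\pm y_B>1-\tau_k$, which excludes the other two labels.

It follows that every split cube contains a block of $\Lambda^0$ or touches a cube of its own size that does. At most $3^dN_0$ cubes of each level are therefore split. Apart from $T$, at most $6^dN_0$ cubes of each level and $6^d\ell^dN_0$ cells are tested.

*Energy cost.* For a configuration $X$, let $P_X(B)$ be the sum of $K_o(X)^2$ over records in which $B$ is tested. Sums over $B$ below include cells. When an amplitude $f$ splits into $f\sin\vartheta$ and $f\cos\vartheta$, the sum of squared derivatives increases by $f^2|\partial_j\vartheta|^2$. By induction,

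$$\|\partial_jK(X)\|^2\le\sum_BP_X(B)[\vartheta_B]_j.\tag{D3}$$

To treat a spin flip, let $X'$ range over configurations that differ from $X$ only in $\zeta_j$, and put $\Delta=\max_{X'}\|K(X')-K(X)\|$. Then $P_{X'}(B)\le2P_X(B)+2\Delta^2$. Integrating Eq. (D3) in $\zeta_j$ gives

$$\Delta^2\le8\sum_B\big(P_X(B)+\Delta^2\big)[\vartheta_B]_j.$$

For large $A$ we have $\sum_B[\vartheta_B]_j\le C\sum_k\gamma_k\le1/16$. Hence $\Delta^2\le16\sum_BP_X(B)[\vartheta_B]_j$.

We insert these bounds into Eq. (A5) and use Eq. (D2) with the count of tests. Writing $\bar N_0=\sum_oP_oN_0$, we obtain for any state of finite energy

$$\sum_oP_o\,\omega_o(\mathcal H)\le\omega(\mathcal H)+C_\ell A^{-2}\bar N_0+C_\ell\frac{(\log L)^4}{L^d}.\tag{D4}$$

The last term comes from the test of $T$. No term grows with the volume at fixed $\bar N_0$.

## APPENDIX E: Removing the domain walls

*Reference states.* Let $\mathcal E^+\ge\mathcal E$ be the minimum of $\omega(\mathcal H)$ subject to $\omega(Y)\ge1-\tau$. It is attained, because $\mathcal H$ has compact resolvent and $Y$ is bounded.

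The coherent state at $\mathbf n^+$ has energy at most $C\varepsilon L^d$, and Poisson statistics give $\langle D^+\rangle\le C/\rho$. We have $y_b=1$ whenever $\int_{b^*}D^+$ is small enough. For large $A$, Markov's inequality therefore gives $\langle Y\rangle\ge1-C_\ell/\rho\ge1-\tau/2$ in this state. In particular, $|\mathcal E^+|\le C\varepsilon L^d$.

If a state $\tilde\omega$ misses the constraint by $\lambda>0$, mixing in this coherent state with relative weight $2\lambda/\tau$ restores it. Hence every state obeys

$$\tilde\omega(\mathcal H)\ge\mathcal E^+-\frac CA L^d\,\big[1-\tau-\tilde\omega(Y)\big]_+.\tag{E1}$$

Let $\omega'$ be a minimizer averaged over block translations. Every block then has energy $\mathcal E^+\ell^d/L^d$ and $\omega'(y_b)\ge1-\tau$. Equations (A3) and (C3) imply

$$\int_b\big[\,|\omega'(h)|+\omega'(D^+)\,\big]\le C_\ell\tau.\tag{E2}$$

*Choice of the cut.* Fix a record $o$. Let $\xi(x)$ be the distance from $\Lambda^0$, taken to be infinite if $N_0=0$. The *collar* consists of the at most $3^dN_0$ blocks of $\Lambda^+$ that touch $\Lambda^0$. Each of them has $y_b>0$, and its cells have been tested.

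Take $w=\sqrt\ell$, so that $w+10\le\ell/8$, and let $r\in[\ell/4,\ell/2]$. Let $F$ be the union of the cells in $\Lambda^+$ that meet $\{\xi\le r+w+2\}$ and whose label is not $+$. With $\varphi_w(x)=w^{-d}\varphi(x/w)$, define

$$\theta_+=\frac\pi2\,\big(\varphi_w*1_{\Lambda^+\cap\{\xi>r\}}\big)\,\big(1-\varphi*1_F\big).\tag{E3}$$

This angle vanishes outside $\Lambda^+$ and for $\xi\le\ell/8$. It equals $\pi/2$ on $\Lambda^+\cap\{\xi\ge3\ell/4\}$. Its set $\Sigma$ lies in the layer $|\xi-r|\le w+10$ of the collar, and we divide $\Sigma$ into two parts.

(i) A point of $\Sigma$ farther than $3$ from $\partial F$ lies in a cell labelled $+$. There $D^+=U$ and $\Theta\le C/w^2$.

(ii) Elsewhere we use $D^++\Theta\le C(1+U)$. The volume of this part is at most $C$ times the number of faces of $\partial F$ in the layer. Such a face separates a cell $I\subset F$ from a cell $I'\not\subset F$. If $I'$ has label $+$, then $I$ has label $0$ and is rough. Otherwise $I$ meets $\{\xi\le r+w+2\}$ and $I'$ does not. In that case $y_I\neq1$, and for a given $I$ the value of $r$ is confined to an interval of bounded length.

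Now average over $r$. A given point or cell meets the layer with probability at most $Cw/\ell$. Each collar block has $\int_bU\le2\alpha\ell^{d-1}$, contains at most $C\alpha\ell^{d-1}$ rough cells, and satisfies Eq. (C2). These statements hold throughout the support of $K_o$. Hence, for some $r$,

$$\int_\Sigma\big[\omega_o(D^+)+\Theta\big]\le CN_0\Big[\frac w\ell\Big(\alpha\ell^{d-1}+\frac{\ell^d}{w^2}\Big)+\alpha^{3/2}\ell^{d-1}\Big]\le C\alpha^{3/2}\ell^{d-1}N_0.\tag{E4}$$

*Energy of the domains.* Glue $\omega_o$ to $\omega'$ with the angle $\theta_+$. For a block not touching $\Lambda^0$, the variable $y_b$ is distributed as in $\omega_o$ if $b\subset\Lambda^+$, and as in $\omega'$ otherwise. By Eq. (D1), the average of $y_b$ over $\Lambda^+$ exceeds $1-\tau$ in $\omega_o$. Therefore

$$\omega^g(Y)\ge1-\tau-CN_0\ell^d/L^d,$$

and Eq. (E1) gives $\omega^g(\mathcal H)\ge\mathcal E^+-C_\ell N_0/A$.

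On the other hand, Eq. (E2) gives

$$\int\eta^2\omega'(h)\le\mathcal E^+\big(1-|\Lambda^+|/L^d\big)+C_\ell\tau N_0.$$

We combine these two bounds with Eqs. (B1), (E2) and (E4), and then use $\mathcal E^+\ge\mathcal E$. The same argument applies to the minus phase. With $\chi_\pm=\sin\theta_\pm$, the result is

$$\int\chi_\pm^2\,\omega_o(h)\ge\mathcal E\frac{|\Lambda^\pm|}{L^d}-\Big[C\alpha^{3/2}\ell^{d-1}+C_\ell\Big(\tau+\frac1A\Big)\Big]N_0.\tag{E5}$$

*Energy of the walls.* The remaining weight $1-\chi_+^2-\chi_-^2$ lies in $[0,1]$ and vanishes for $\xi\ge\ell$. It equals $1$ on $b^*$ for every block $b\subset\Lambda^0$. These neighborhoods have bounded overlap, and Eq. (D1) gives $u_b>\alpha\ell^{d-1}$ for each of them. By Eq. (A3),

$$\int(1-\chi_+^2-\chi_-^2)\,\omega_o(h)\ge\big(c\alpha\ell^{d-1}-C_\ell\varepsilon\big)N_0.\tag{E6}$$

We add Eqs. (E5) and (E6), using $|\Lambda^+|+|\Lambda^-|=L^d-\ell^dN_0$ and $|\mathcal E|\le C\varepsilon L^d$:

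$$\omega_o(\mathcal H)-\mathcal E\ge\Big[(c\alpha-C\alpha^{3/2})\ell^{d-1}-C_\ell\Big(A\varepsilon+\frac1A\Big)\Big]N_0.$$

Choose $\alpha$ so that the first term is positive, and fix $\ell$. Then take $A$ large enough to absorb $C_\ell/A$ and the term $C_\ell A^{-2}$ of Eq. (D4). Finally take $\varepsilon_0$ small. Averaging over records gives, for every state of finite energy,

$$\omega(\mathcal H)-\mathcal E\ge c\,\bar N_0-C(\log L)^4L^{-d}.\tag{E7}$$

*Proof of Theorem 1.* The boundary of $\Lambda^+$ lies on $\Lambda^0$, so its area is at most $CN_0$. By the $L^1$ Poincaré inequality on the torus, either $\Lambda^+$ or its complement has volume at most $CLN_0$. For one sign, therefore, $|T\setminus\Lambda^\pm|\le CLN_0$. On the support of $K_o$ this implies

$$1-|Y|\le\tau+CN_0/L^{d-1}.$$

Summing Eq. (C3) over blocks gives $\mathcal D\le C(1-|Y|+L^{-d}\int U)$. Averaged over its outcomes, the measurement leaves the distribution of $Y$ unchanged. Equations (A3), (A4) and (E7) then yield

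$$\omega(\mathcal D)\le C\varepsilon+C\,\frac{\omega(\mathcal H)-\mathcal E}{L^{d-1}}+C\,\frac{(\log L)^4}{L^{2d-1}}.$$

For $L\ge\rho^2$ the last term is at most $C/\rho\le C\varepsilon$. Since $\mathcal H-\mathcal E=(H-E_L)/\rho$, this is Eq. (9). ∎
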